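# Crystallization of nuclei and interacting electrons in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove crystallization for classical point nuclei and spinless quantum electrons in one dimension, described by the full many-body Schrödinger operator with Coulomb potential $-|x|$. On a ring with closed-shell boundary conditions, the equally spaced chains are the only minimizers of the Born–Oppenheimer energy. This holds for every integer nuclear charge, every number of nuclei and every density. For a fractional charge $p/q$, every minimizer repeats after $q$ nuclei. In a box at fixed density and integer charge, we show that the excess energy controls the distortion of the chain, uniformly in its length. We deduce that, seen from a typical nucleus, the nuclei and the electrons converge to a unique periodic limit. Crystallization with mobile nuclei was previously known in the continuum for one-dimensional models of Thomas–Fermi type.

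## 1. Introduction

The subject of this paper is the family of operators
$$H(R)=-\Delta-\sum_{i<j}|x_i-x_j|+Z\sum_{i,k}|x_i-R_k|-Z^2\sum_{k<l}|R_k-R_l|\quad\text{on }\bigwedge^N L^2(0,L),$$
together with their periodic counterparts. They describe $M$ classical nuclei of charge $Z$ and $N=ZM$ spinless electrons, interacting through the one-dimensional Coulomb potential. The lowest eigenvalue of $H(R)$ is the Born–Oppenheimer energy. We ask whether minimizing it over the nuclear positions $R$ produces a crystal.

Proving that the ground state of a large neutral system of nuclei and electrons becomes periodic is an old problem. It appears in both of Simon's lists [Sim84, Sim00] and is reviewed in [BL15]. Most results concern classical particles; see [Ven78, GR79, The06] and the recent announcement [MS26]. For quantum electrons in the continuum, the positive charge is usually prescribed, either as a lattice [Fef85, CLL98] or as a uniform background. In the latter case, one-dimensional electrons form a Wigner crystal [BrL75, JJ14]. When the nuclei may move, periodicity has been proved for half-filled lattice models [KL86, KL87, LN95].

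The closest earlier result is due to Blanc and Le Bris [BLB02]. They proved crystallization in one dimension with the electrons treated in the Thomas–Fermi–von Weizsäcker approximation. It is the only result on continuum electrons with optimized nuclear positions recorded in [BL15]. We know of no published counterpart for the many-body Schrödinger operator.

Our starting point is the idea behind the non-degeneracy theorem of Carvalho Corso [Cor25], which is related to Girardeau's Bose–Fermi map [Gir60]. In one dimension, antisymmetry can be traded for a Dirichlet condition on the simplex of ordered configurations, and there the ground state is positive. We apply this reduction while also ordering the nuclei. The Coulomb energy then becomes a convex function of all positions jointly, and positivity lets us carry this convexity over to the quantum problem. We obtain the following results.

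1. On a ring, for integer $Z$, the minimizers are exactly the equally spaced chains, at every density.
2. For $Z=p/q$, every minimizer on the ring repeats after $q$ nuclei. At low density there is no shorter period, as in Peierls' picture.
3. In a box, for integer $Z$, the distortion of the chain is bounded by the excess energy, uniformly in $M$.
4. Ground states in a box, and all states with the same energy per atom, have one and the same periodic thermodynamic limit.

## 2. Main results

We first fix the two models, then state the theorems and describe their proofs.

### 2.1. Notation

Let $M,N\in\mathbb N$ and $L>0$, and put $Z=N/M$ and $a=L/M$. For an even function $g$, consider the potential energy
$$\sum_{i<j}g(x_i-x_j)-Z\sum_{i,k}g(x_i-R_k)+Z^2\sum_{k<l}g(R_k-R_l).$$
We call it $V(x,R)$ when $g(t)=-|t|$. We call it $V^{\rm per}(x,R)$ when $g$ is the $L$-periodic Coulomb potential $G$, given by $G(t)=-|t|+t^2/L$ for $|t|\le L$.

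*The ring.* Let $\mathcal Q^{\rm per}$ be the space of antisymmetric $\Psi\in H^1_{\rm loc}(\mathbb R^N)$ that are $L$-periodic in each variable if $N$ is odd, and $L$-antiperiodic if $N$ is even. Let $H^{\rm per}(R)=-\Delta+V^{\rm per}(\cdot,R)$ be the operator on $\bigwedge^NL^2(0,L)$ with this form domain, and let $E^{\rm per}(R)$ be its lowest eigenvalue. Nuclei on the ring are labelled increasingly, with $R_{k+M}=R_k+L$.

*The box.* A *state* is a pair $(\Psi,R)$, where $\Psi\in H^1_0((0,L)^N)$ is antisymmetric and normalized, and $0\le R_1\le\dots\le R_M\le L$. We set
$$\mathcal E(\Psi,R)=\int|\nabla\Psi|^2+V(\cdot,R)|\Psi|^2,\qquad E_M=\min_{(\Psi,R)}\mathcal E(\Psi,R).$$
We write $\langle\cdot\rangle_\Psi$ for the expectation with respect to $N!\,|\Psi|^2dx$ on the simplex
$$S=\{0<x_1<\dots<x_N<L\}.$$

### 2.2. Main results

On the ring, crystallization is exact for every finite system.

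**Theorem 2.1 (Crystallization on the ring).** *Let $M,N\ge2$ and $L>0$, and write $Z=p/q$ in lowest terms. Then $E^{\rm per}$ attains its minimum, and every minimizer $R$ has the following properties.*

1. *The nuclei are distinct, and $R_{k+q}=R_k+qa$ for all $k$. In particular, if $Z$ is an integer, the minimizers are exactly the equally spaced configurations.*
2. *If $\Psi$ is the ground state of $H^{\rm per}(R)$, then $|\Psi|^2$ is invariant under translating all electrons by $qa$.*
3. *If $a>4q(p^2+\pi^2p^3)$, then $qa$ is the smallest period of the set of nuclei.*

**Remark 2.2 (Boundary condition).** The choice between periodic and antiperiodic functions is the parity condition of [Cor25]. It is also the choice for which the free Fermi sea is a closed shell. We make no claim for the opposite parity.

Walls destroy the exact symmetry. The next theorem shows that they distort the chain only by a bounded amount.

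**Theorem 2.3 (Stability of the chain in a box).** *Let $Z\in\mathbb N$ and $a>0$, and take $N=ZM$, $L=aM$. There is $C=C(Z,a)$ such that, for all $M$ and $\delta\ge0$, every state with $\mathcal E(\Psi,R)\le E_M+\delta$ satisfies*
$$\sum_{k=1}^{M-1}\min\{(R_{k+1}-R_k-a)^2,\,1\}\le C(1+\delta).$$

Thus, in a ground state, at most $C\varepsilon^{-2}$ spacings differ from $a$ by more than $\varepsilon\le1$, however long the chain is. The electrons become periodic as well.

**Theorem 2.4 (Periodic thermodynamic limit).** *In the setting of Theorem 2.3, the limit $e_\infty=\lim E_M/M$ exists. Moreover, there is a random sequence $(\xi_j)_{j\in\mathbb Z}$, whose law depends only on $Z$ and $a$, with the following properties.*

1. *The sequence $(\xi_{j+Z}-a)_j$ has the same law as $(\xi_j)_j$.*
2. *Let $(\Psi^M,R^M)$ be any states with $\mathcal E(\Psi^M,R^M)/M\to e_\infty$. Then, for every $\ell\in\mathbb N$ and every bounded Lipschitz function $f$ on $\mathbb R^{2\ell+1}$,*
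$$\frac1M\sum_{\ell<k\le M-\ell}\Big|\big\langle f\big((x_{Zk+j}-R^M_k)_{|j|\le\ell}\big)\big\rangle_{\Psi^M}-\mathbb E f\big((\xi_j)_{|j|\le\ell}\big)\Big|\longrightarrow0 .$$
3. *For such states there are sets $\mathcal K_M\subset\{1,\dots,M\}$ with $|\mathcal K_M|/M\to1$ such that, for any $k_M\in\mathcal K_M$,*
$$R^M_{k_M+j}-R^M_{k_M}\to ja\quad\text{for all }j\in\mathbb Z,$$
*and $(x_{Zk_M+j}-R^M_{k_M})_j$ converges to $(\xi_j)_j$ in finite-dimensional distributions.*

Part 3 is crystallization at fixed density in the sense of [BL15, Sections 2.1 and 2.4], with no need to pass to a subsequence.

**Remark 2.5 (Scope).** The density has to be prescribed, because spinless atoms do not bind in this model (Remark 4.2). Our proofs rely on the ordering of the particles and on the potential $-|x|$, so they say nothing about three dimensions. They also do not cover electrons with spin, for which a chain with $Z=1$ is expected to dimerize. See [SV26] for numerical evidence in a related model.

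### 2.3. Outline of the proofs

In Section 4 we unfold the simplex into a convex alcove, on which the Coulomb energy is a convex function minus the square of the total dipole moment. Once the path of the electronic centre of mass is frozen, the Feynman–Kac integral is log-concave in $R$. Averaging $R$ over cyclic relabellings therefore does not raise the energy. Non-degeneracy of the ground state makes the energy analytic in $R$, and this excludes all other minimizers.

Several ingredients have a history. Ordered coordinates for the Coulomb gas go back at least to Baxter [Bax63]. Log-concavity of path integrals is due to Brascamp and Lieb [BrL75, BrL76], who applied it to jellium; log-concavity on an alcove appears, for a different purpose, in [HZ26]. Convexity was used for classical chains by Ventevogel [Ven78]. The new point is to treat the nuclei as convex variables together with the electron paths.

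For the box we need a remainder in this convexity that is uniform in $M$. In Section 5 we drive the diffusion of a given state and that of the crystal with the same Brownian motion. This is the coupling used by Borell [Bor00] and Lehec [Leh13] for inequalities of Prékopa–Leindler type. An electron that visits two neighbouring nuclei detects any error in their spacing. To show that such visits occur, uniformly in $M$, we resample Brownian bridges in the manner of Corwin and Hammond [CH14]. Section 6 compares the box with the alcove and proves Theorems 2.3 and 2.4.

## 3. Background

We collect here the known results used below.

**Theorem 3.1 (Reduction to the simplex; [Cor25, Theorem 2.3 and Sections 4.2–4.3]).** *The map $\Psi\mapsto\sqrt{N!}\,\Psi|_S$ preserves the $L^2$-norm, the kinetic energy and the expectation of any symmetric potential. It maps the antisymmetric functions in $H^1_0((0,L)^N)$ onto $H^1_0(S)$. It maps $\mathcal Q^{\rm per}$ onto the space of $u\in H^1(S)$ that vanish on the faces $x_i=x_{i+1}$ and satisfy $u(0,x')=u(x',L)$. The ground state of $H^{\rm per}(R)$ is non-degenerate.*

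**Lemma 3.2 (Prékopa [Pre73]).** *If $f\ge0$ is log-concave on $\mathbb R^m\times\mathbb R^n$, then $z\mapsto\int f(y,z)\,dy$ is log-concave.*

Let $B$ be a standard Brownian motion, and let $P_y$ be the law of $y+\sqrt2B$.

**Lemma 3.3 (Semigroup and ground-state diffusion).** *Let $\Omega\subset\mathbb R^N$ be open and convex. Let $U$ be continuous on $\Omega$, bounded below, and bounded on bounded sets. Let $K=-\Delta+U$ with Dirichlet conditions.*

1. *We have $(1_\Omega e^{T\Delta/n}1_\Omega e^{-TU/n})^n\to e^{-TK}$ strongly, and*
$$(e^{-TK}f)(y)=\int 1_{\{\omega[0,T]\subset\Omega\}}\,e^{-\int_0^TU(\omega)}f(\omega_T)\,P_y(d\omega).$$
2. *Suppose $K$ has a normalized positive ground state $u\in C^2(\Omega)$, with eigenvalue $\lambda$. Then the equation*
$$dX=2\nabla\log u(X)\,d\tau+\sqrt2\,dB,\qquad X(0)\sim u^2dx,$$
*has a unique strong solution. The solution is stationary and stays in $\Omega$, and its law on $[0,T]$ is*
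$$u(y)\,u(\omega_T)\,1_{\{\omega[0,T]\subset\Omega\}}\,e^{\lambda T-\int_0^TU(\omega)}\,P_y(d\omega)\,dy.\tag{3.1}$$

Part 1 consists of Kato's product formula [Kat78] and the Feynman–Kac formula. Part 2 is the ground-state transformation [Sim79]; the solution is strong because the drift is locally Lipschitz.

**Lemma 3.4 (Entropy of a drifted Brownian motion; [Leh13, Proposition 1]).** *Let $b$ be adapted to a filtration for which $B$ is a Brownian motion. The law $Q$ of $y+2\int_0^\tau b+\sqrt2B(\tau)$ on $[0,T]$ has relative entropy $\mathrm{Ent}(Q|P_y)\le\mathbb E\int_0^T|b|^2$.*

We combine this with two elementary inequalities, valid for measurable $h$ with values in $[0,\infty]$ and for events $\mathcal N$:
$$\int h\,dQ+\mathrm{Ent}(Q|P)\ge-\log\int e^{-h}dP,\qquad Q(\mathcal N)\log\frac1{P(\mathcal N)}\le \mathrm{Ent}(Q|P)+\log2.\tag{3.2}$$

**Lemma 3.5 (Ray–Knight; [RY99, Chapter XI, §2]).** *Run a one-dimensional Brownian motion from one endpoint of an interval until it hits the other. Almost surely, its occupation measure has a continuous density that is strictly positive in the interior of the interval.*

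## 4. Crystallization on the ring

This section proves Theorem 2.1. We assume $N\ge2$.

### 4.1. The Coulomb energy on the alcove

Define the convex sets
$$\mathcal A=\{x\in\mathbb R^N:x_1<\dots<x_N<x_1+L\},\qquad\mathcal R=\{R\in\mathbb R^M:R_1\le\dots\le R_M\le R_1+L\}.$$
Extend their elements by $x_{i+N}=x_i+L$ and $R_{k+M}=R_k+L$. Put $n_x(t)=\max\{i\in\mathbb Z:x_i\le t\}$, and define $n_R$ in the same way. The electric field $F=Zn_R-n_x$ is $L$-periodic. We set
$$W(x,R)=\int_0^LF(t)^2\,dt,\qquad D(x,R)=\sum_{i=1}^Nx_i-Z\sum_{k=1}^MR_k .$$
For $i,k\in\mathbb Z$, let $\alpha_{ik}\in[0,2Z]$ be twice the area of
$$\{(s,s')\in(i-1,i]\times(Z(k-1),Zk]:\ s<s'\}.$$
With $t_\pm=\max\{\pm t,0\}$, define the non-negative convex functions
$$w_{ik}(t)=\alpha_{ik}t_++(2Z-\alpha_{ik})t_-=Z|t|+(\alpha_{ik}-Z)t .$$

**Lemma 4.1 (Joint convexity).** *For $(x,R)\in\mathcal A\times\mathcal R$,*
$$V^{\rm per}=\int_0^L\Big(F-\frac DL\Big)^2=W-\frac{D^2}L,\tag{4.1}$$
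$$W=\sum_{i=1}^N\sum_{k\in\mathbb Z}w_{ik}(x_i-R_k),\qquad V=\sum_{i=1}^N\sum_{k=1}^Mw_{ik}(x_i-R_k).\tag{4.2}$$
*The first sum in (4.2) is locally finite. In particular, $W$ is convex in $(x,R)$, and $0\le V\le W$. If $x_1,\dots,x_N$ and $R_1,\dots,R_M$ lie in $[0,L]$, then $V=W$.*

*Proof.* We have $n_x(t)=\sum_{i=1}^N(\lfloor(t-x_i)/L\rfloor+1)$. Hence $\int_0^Ln_x=NL-\sum_ix_i$, and so $\int_0^LF=D$.

On the ring, the charge distribution is $\mu=F'$, and $-G''=2\delta_0-2/L$. Therefore $(G*\mu)'=-2(F-D/L)$. As $G(0)=0$, an integration by parts gives
$$V^{\rm per}=\frac12\int G*\mu\,d\mu=\int_0^L\Big(F-\frac DL\Big)F .$$
This is (4.1).

Next, let $\tilde x(s)=x_{\lceil s\rceil}$ and $\tilde R(s)=R_{\lceil s/Z\rceil}$. Then $\tilde x(s)\le t$ if and only if $s\le n_x(t)$. Likewise, $\tilde R(s)\le t$ if and only if $s\le Zn_R(t)$. It follows that
$$F(t)^2=2\iint\Big(1_{\{s<s'\}}1_{\{\tilde R(s')\le t<\tilde x(s)\}}+1_{\{s>s'\}}1_{\{\tilde x(s)\le t<\tilde R(s')\}}\Big)\,ds\,ds' .$$
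The integrand is invariant under $(s,s',t)\mapsto(s+N,s'+N,t+L)$. Its integral over $\{0\le t<L\}$ thus equals its integral over $\{0<s\le N\}$. Integrating first in $t\in\mathbb R$ gives the formula for $W$. For bounded $(x,R)$, the terms with $|k|$ large vanish.

On the line, $V=\int_{\mathbb R}F_0^2$, where
$$F_0(t)=Z\,\#\{1\le k\le M:R_k\le t\}-\#\{1\le i\le N:x_i\le t\}.$$
The same computation with $s,s'\in(0,N]$ gives the formula for $V$, for all ordered $x$ and $R$. If all particles lie in $[0,L]$, then $F_0=F1_{(0,L)}$ almost everywhere, so $V=W$. ∎

For integer $Z$, we assign electron $i$ to the nucleus $k(i)=\lceil i/Z\rceil$. If $i=Z(k-1)+m$ with $1\le m\le Z$, then $\alpha_{ik}=2Z-2m+1$. Thus $w_{i,k(i)}(t)\ge|t|$, and
$$W(x,R)\ge\sum_{i=1}^N|x_i-R_{k(i)}|.\tag{4.3}$$

**Remark 4.2 (No binding).** For integer $Z$, the terms of $V$ with $k=k(i)$ add up to the potential energy of $M$ isolated atoms. Drop the other terms, and drop the ordering constraints between different atoms. This shows that, on the whole line, the energy is at least $M$ times that of a single atom.

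### 4.2. Reduction to the alcove

For $c\in\{0,1\}$ and $R\in\mathcal R$, let
$$K_c(R)=-\Delta+U_c(\cdot,R),\qquad U_c=W-c\,D^2/L\ge0,$$
act on $L^2(\mathcal A)$ with Dirichlet conditions. Let $\lambda_c(R)$ be the bottom of its spectrum. The case $c=0$ will serve for the box.

**Lemma 4.3 (Unfolding).** *We have $E^{\rm per}(R)=\lambda_1(R)$.*

*Proof.* The isometry $\kappa x=(x_2,\dots,x_N,x_1+L)$ preserves $\mathcal A$ and $U_1=V^{\rm per}$. The sets $\kappa^jS$, $j\in\mathbb Z$, tile $\mathcal A$. By Theorem 3.1, $E^{\rm per}(R)$ is the minimum of the Rayleigh quotient, integrated over $S$, among $\kappa$-invariant functions on $\mathcal A$ that vanish on $\partial\mathcal A$.

Given $v\in C_c^\infty(\mathcal A)$, the function $u=(\sum_j|v\circ\kappa^j|^2)^{1/2}$ is of this kind. Its norm and potential energy on $S$ equal those of $v$ on $\mathcal A$. Its kinetic energy is no larger, by Cauchy–Schwarz. Hence $E^{\rm per}\le\lambda_1$.

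Conversely, let $u$ be a $\kappa$-invariant minimizer. Let $s(x)=N^{-1}\sum_ix_i$, and let $0\ne\chi\in C_c^\infty(\mathbb R)$. Since $S$ is bounded and $s\circ\kappa=s+L/N$, the Rayleigh quotient of $\chi(s/n)u$ on $\mathcal A$ tends to $E^{\rm per}$ as $n\to\infty$. ∎

### 4.3. Averaging the nuclei

Let $d=\gcd(M,N)$, so that $N=pd$, $M=qd$ and $L/d=qa$. Define
$$(\sigma x)_i=x_{i+p}-qa,\qquad(\sigma R)_k=R_{k+q}-qa .$$
These maps are affine isometries of $\mathcal A$ and $\mathcal R$, and $\sigma^d$ is the identity. They preserve $\sum_{i=1}^Nx_i$ and $\sum_{k=1}^MR_k$. Since $Zq=p$, the field of $(\sigma x,\sigma R)$ is $F(\cdot+qa)$. Hence
$$U_c(\sigma x,\sigma R)=U_c(x,R).$$

**Proposition 4.4 (Averaging does not raise the energy).** *Let $c\in\{0,1\}$ and $R\in\mathcal R$. If $R'$ is a convex combination of $R,\sigma R,\dots,\sigma^{d-1}R$, then $\lambda_c(R')\le\lambda_c(R)$.*

*Proof.* Write $x\in\mathcal A$ as $y+s(1,\dots,1)$, where $s\in\mathbb R$ and $y$ lies in the bounded convex set $\Sigma=\{y\in\mathcal A:\sum_iy_i=0\}$. The function $f(x)=e^{-s^2}$ is positive and belongs to $L^2(\mathcal A)$. For $\varepsilon=T/n$, put
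$$I_n(R)=\int_{\mathcal A^{n+1}}f(x^0)f(x^n)\prod_{m=1}^n\frac{e^{-|x^m-x^{m-1}|^2/4\varepsilon}}{(4\pi\varepsilon)^{N/2}}\,e^{-\varepsilon U_c(x^m,R)}\,dx^0\cdots dx^n .$$
Fix $s^0,\dots,s^n$, and let $J(R)$ be the integral over $(y^0,\dots,y^n)\in\Sigma^{n+1}$.

Restrict $R$ to a slice of $\mathcal R$ on which $\sum_kR_k$ is constant. There, $D(x^m,R)$ depends only on $s^m$. By Lemma 4.1, the integrand is then log-concave in $(y^0,\dots,y^n,R)$. By Lemma 3.2, $J$ is log-concave on the slice.

The substitution $y^m\mapsto\sigma y^m$ shows that $J(\sigma R)=J(R)$. Hence $J(R')\ge J(R)$. Integrating over the $s^m$ gives $I_n(R')\ge I_n(R)$. Letting $n\to\infty$ and using Lemma 3.3, we obtain
$$\langle f,e^{-TK_c(R')}f\rangle\ge\langle f,e^{-TK_c(R)}f\rangle .$$

It remains to check that $-T^{-1}\log\langle f,e^{-TK_c}f\rangle\to\lambda_c$ as $T\to\infty$. The functions $v$ with $|v|\le Cf$ for some $C$ are dense in $L^2(\mathcal A)$. By positivity of the semigroup, they satisfy $\langle v,e^{-TK_c}v\rangle\le C^2\langle f,e^{-TK_c}f\rangle$. Therefore $\lambda_c$ lies in the support of the spectral measure of $f$, which gives the limit. ∎

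### 4.4. Proof of Theorem 2.1

A minimizer exists because $E^{\rm per}$ is continuous on the compact set $(\mathbb R/L\mathbb Z)^M$.

*Step 1: the nuclei of a minimizer are distinct.* Suppose two nuclei sit at $r$. Move them to $r\pm\varepsilon$ and keep the electronic ground state, whose density we call $\rho$. For small $\varepsilon$,
$$G(t-r-\varepsilon)+G(t-r+\varepsilon)-2G(t-r)=\frac{2\varepsilon^2}L-2\big(\varepsilon-\operatorname{dist}(t,r)\big)_+ ,$$
where the distance is taken on the ring. The energy therefore changes by at most
$$Z^2G(2\varepsilon)+O(\varepsilon^2)+2Z\varepsilon\int_{\operatorname{dist}(t,r)<\varepsilon}\rho(t)\,dt=-2Z^2\varepsilon+o(\varepsilon).$$
This contradicts minimality.

*Step 2: analyticity.* Let $R^0$ and $R^1$ be interior points of $\mathcal R$, and put $R^t=(1-t)R^0+tR^1$. Let $I$ be the open interval of those $t$ for which $R^t$ is interior. We claim that $t\mapsto E^{\rm per}(R^t)$ is real analytic on $I$.

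Let $\vartheta_t$ be the increasing map of $\mathbb R$ that sends each $[R^0_k,R^0_{k+1}]$ affinely onto $[R^t_k,R^t_{k+1}]$. It is bi-Lipschitz, it is affine in $t$, and it commutes with translation by $L$. The substitution $x_i=\vartheta_t(y_i)$ therefore maps $\mathcal Q^{\rm per}$ onto itself. By (4.1), the potential becomes
$$\int_0^LF^2\vartheta_t'-\frac1L\Big(\int_0^LF\vartheta_t'\Big)^2,$$
where $F$ is the field of $(y,R^0)$. This is a polynomial in $t$ with coefficients bounded on $S$. The Jacobian and the kinetic coefficients are products of integer powers of the positive slopes of $\vartheta_t$.

Give $\mathcal Q^{\rm per}$ its $H^1$ inner product. After the substitution, the form of $H^{\rm per}(R^t)+1$ is represented by a bounded, positive, invertible operator $\mathsf A_t$. The $L^2$ inner product is represented by a compact operator $\mathsf B_t$. Both depend analytically on $t$. The largest eigenvalue of $\mathsf A_t^{-1/2}\mathsf B_t\mathsf A_t^{-1/2}$ is $(1+E^{\rm per}(R^t))^{-1}$. It is simple by Theorem 3.1, and hence analytic.

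*Step 3: periodicity.* Let $R^1$ be a minimizer, and put $R^0=d^{-1}\sum_{j=0}^{d-1}\sigma^jR^1$. Both points are interior, by Step 1. Suppose that $R^0\ne R^1$.

By Lemma 4.3 and Proposition 4.4, $R^t$ is a minimizer for $0\le t\le1$. By Step 2, it is a minimizer for all $t\in I$. The vector $R^1-R^0$ is non-zero and has zero sum, so it is not constant. Some spacing $R^t_{k+1}-R^t_k$ therefore decreases strictly with $t$, and $t_*=\sup I$ is finite. By continuity, $R^{t_*}$ is a minimizer with two coinciding nuclei. This contradicts Step 1.

Thus $R^1=R^0$ is fixed by $\sigma$, which is part 1. For integer $Z$, all equally spaced configurations have the same energy, so all of them are minimizers. Translation by $qa$ now commutes with $H^{\rm per}(R^1)$, and part 2 follows from non-degeneracy.

*Step 4: the smallest period.* Suppose a minimizer is invariant under translation by $L/n$. Since the nuclei are distinct, $n$ divides $M$. Moreover,
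$$F(t+L/n)-F(t)\in N/n+\mathbb Z$$
for every electron configuration. If $n$ does not divide $N$, then $N/n=p(M/n)/q$ is at distance at least $1/q$ from $\mathbb Z$. In that case (4.1) gives
$$E^{\rm per}\ge\frac L{4q^2}=\frac{da}{4q}.$$

For comparison, choose $d$ disjoint unit intervals in $(0,L)$. Put $q$ nuclei in each, together with $p$ electrons in its lowest Dirichlet orbitals. Then $|F|\le p$ on these intervals, and $F=0$ elsewhere in $(0,L)$. The energy of this trial state is at most $d(p^2+\pi^2p^3)$. Under the assumption of part 3, $n$ must therefore divide $N$, and hence $d$. ∎

## 5. Stability of the crystal

From now on, $Z\in\mathbb N$ and $a>0$ are fixed, $N=ZM$ and $L=aM$. Constants may depend on $Z$ and $a$. They do not depend on $M$ unless we say so.

Let $M\ge2$. Write $\mathfrak k_R$ for the quadratic form of $K_0(R)$, and put
$$R^*_k=(k-\tfrac12)a,\qquad\lambda^*=\lambda_0(R^*).$$
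Here $q=1$, so the fixed points of $\sigma$ are the translates of $R^*$. Since $\lambda_0$ is translation invariant, Proposition 4.4 gives
$$\lambda_0(R)\ge\lambda^*\quad\text{for all }R\in\mathcal R.\tag{5.1}$$

By (4.3), $K_0(R^*)$ has compact resolvent. Its normalized positive ground state $\Phi$ is unique, by Perron–Frobenius, and hence $\sigma$-invariant. It belongs to $C^2(\mathcal A)$ because $W$ is locally Lipschitz. The goal of this section is the following quantitative form of (5.1).

**Proposition 5.1 (Stability inequality).** *For every $\eta\in(0,\frac12]$ there are $C_\eta$ and $M_\eta$ with the following property. Let $M\ge M_\eta$ and $R\in\mathcal R$. Let $u\in H^1_0(\mathcal A)$ be normalized, with $\mathfrak k_R(u)<\lambda^*+\delta$. Then*
$$\sum_{k=1}^M\min\{(R_{k+1}-R_k-a)^2,1\}\le C_\eta\delta .\tag{5.2}$$
*Moreover, there is a coupling $(x,x^*)$ of $|u|^2dx$ and $\Phi^2dx$ such that*
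$$\sum_{i=1}^N\mathbb E\min\Big\{\big((x_i-R_{k(i)})-(x^*_i-R^*_{k(i)})\big)^2,1\Big\}\le\eta N+C_\eta\delta .\tag{5.3}$$

### 5.1. Uniform bounds for the crystal

Let $\varphi=\nabla\log\Phi$, and let $X^*$ be the stationary diffusion associated with $\Phi$ by Lemma 3.3.

**Lemma 5.2 (Local bounds).** *We have $\lambda^*\le CM$. For all $i$ and $0<\varepsilon\le1$,*
$$\mathbb E\Big[\varphi_i(X^*)^2+|X^*_i-R^*_{k(i)}|+(X^*_{i+1}-X^*_i)^{-2}\Big]\le C,\qquad\mathbb E\sup_{\tau\le\varepsilon}|X_i^*(\tau)-X_i^*(0)|\le C\sqrt\varepsilon .$$

*Proof.* Confine electron $i$ to $((i-1)a/Z,\,ia/Z)$. Then $|F|\le Z$, and a product trial state gives $\lambda^*\le CM$.

The numbers $\int(\partial_i\Phi)^2+|x_i-R^*_{k(i)}|\Phi^2$ are $Z$-periodic in $i$, by $\sigma$-invariance. By (4.3), their sum over $1\le i\le N$ is at most $\lambda^*$. Each of them is therefore bounded by $C$.

The third term is controlled by Hardy's inequality in the variable $x_i$, since $\Phi$ vanishes at $x_i=x_{i+1}$. The last bound follows from the stochastic differential equation and the bound on $\varphi_i$. ∎

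### 5.2. Recurrence

**Lemma 5.3 (Uniform recurrence).** *For every $\eta\in(0,1)$ there are $T,\mu>0$ and $M_\eta$ with the following property. For $M\ge M_\eta$ and each $i$, with probability at least $1-\eta$,*
$$\big|\{\tau\in[0,T]:X_i^*(\tau)-R^*_{k(i)}\in I\}\big|\ge\mu|I|\quad\text{for all intervals }I\subset[-a-1,a+1].\tag{5.4}$$

*Proof. Step 1: reaching a given level.* We find $T$ such that, for large $M$, the path $X_i^*$ exceeds $h=R^*_{k(i)}+a+2$ before time $T$ with probability at least $1-\eta/4$. By $\sigma$-invariance, we may assume $Z<i\le2Z$.

Take parameters $n\in\mathbb N$, $\Lambda>0$, $r\in(0,1/n)$ and $\varepsilon\in(0,1)$, and assume $N\ge2Z+n$. Consider a time window $[m\varepsilon,(m+1)\varepsilon]$, and write $y_j=X_j^*(m\varepsilon)$. We call the window *good* if the following hold.

- $y_{i+n}\ge h+2$.
- The points $y_{i-1},\dots,y_{i+n}$ lie in $[-\Lambda,\Lambda]$, and consecutive ones are at least $r$ apart.
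- For $i\le j<i+n$, we have $|X^*_j-y_j|\le r/8$ at the end of the window.
- For $j\in\{i-1,i+n\}$, we have $|X^*_j-y_j|\le r/8$ throughout the window.

Choose first $n$, then $\Lambda$ and $r$, and finally $\varepsilon$. By Lemma 5.2 and Markov's inequality, this can be done so that each window is good with probability at least $1-\eta/16$, uniformly in $M$.

Let $T=2\nu\varepsilon$ with $\nu\in\mathbb N$. Condition on the paths $X_j^*$ with $j\in\{1,\dots,N\}\setminus\{i,\dots,i+n-1\}$, and on $X^*(m\varepsilon)$ for $0\le m\le2\nu$. This determines which windows are good. By (4.2),
$$W(x,R^*)=\sum_{j=1}^Nv_j(x_j),\qquad v_j(t)=\sum_{k\in\mathbb Z}w_{jk}(t-R_k^*).$$
The functions $v_j$ are continuous, non-negative and independent of $M$.

By (3.1), the pieces of the remaining $n$ paths in different windows are conditionally independent. In each window, their law is that of independent Brownian bridges $\omega_i,\dots,\omega_{i+n-1}$, multiplied by the weight
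$$1_{\{X^*_{i-1}<\omega_i<\dots<\omega_{i+n-1}<X^*_{i+n}\}}\exp\Big(-\int\sum_{j=i}^{i+n-1}v_j(\omega_j)\,d\tau\Big)\tag{5.5}$$
and then normalized. The weight is at most one, and hence so is the normalizing constant.

Consider a good window, and put $z_j=\max\{y_j,\,h+1+(j-i)r\}$. The points
$$y_{i-1},\ z_i,\ \dots,\ z_{i+n-1},\ y_{i+n}$$
increase by steps of at least $r$. Let $\bar\omega_j$ move linearly from $y_j$ to $z_j$ in the first half of the window, and back in the second half. Consider the event that $|\omega_j-\bar\omega_j|\le r/4$ throughout the window, for all $i\le j<i+n$.

On this event the ordering in (5.5) holds, $\omega_i$ exceeds $h$, and the weight is bounded below. The endpoints of the bridges are within $r/8$ of those of $\bar\omega_j$. By the Cameron–Martin formula, the probability of the event under the free bridges is bounded below as well. Both bounds depend only on $n,\Lambda,r,\varepsilon$. So in each good window, $X_i^*$ exceeds $h$ with conditional probability at least some $c>0$.

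By Markov's inequality, at least $\nu$ of the $2\nu$ windows are good, except with probability $\eta/8$. The probability of never exceeding $h$ is thus at most $\eta/8+(1-c)^\nu$. This is at most $\eta/4$ for large $\nu$.

The reflection $x_j\mapsto L-x_{N+1-j}$ preserves $\mathcal A$ and $W(\cdot,R^*)$, and hence the law of $X^*$. It yields the same estimate for falling below $R^*_{k(i)}-a-2$. So, with probability at least $1-\eta/2$, the range of $X_i^*-R^*_{k(i)}$ on $[0,T]$ contains $[-a-2,a+2]$.

*Step 2: occupation times.* Let $\mathcal N_\mu$ be the set of paths that have this range property but violate (5.4). Such a path hits one endpoint of the interval, and later the other. By the strong Markov property and Lemma 3.5,
$$\sup_yP_y(\mathcal N_\mu)\to0\quad\text{as }\mu\downarrow0 .$$
Compare the law of $X_i^*$ on $[0,T]$ with that of $X_i^*(0)+\sqrt2B_i$. By Lemmas 3.4 and 5.2, the relative entropy is at most $CT$. The second inequality in (3.2) then gives $\mathbb P(X_i^*\in\mathcal N_\mu)\le\eta/2$ for some $\mu>0$ independent of $M$. ∎

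### 5.3. Proof of Proposition 5.1

*Step 1: regularization.* It suffices to treat functions of the form
$$u=c\,(u_0^2+\varepsilon^2\Phi^2)^{1/2},$$
where $u_0\in C_c^\infty(\mathcal A)$ is real, $\varepsilon>0$, and $c$ normalizes $u$. Indeed, such a function satisfies
$$\mathfrak k_R(u)\le c^2\big(\mathfrak k_R(u_0)+\varepsilon^2\mathfrak k_R(\Phi)\big).$$
Here $\mathfrak k_R(\Phi)$ is finite, because the fields of $(x,R)$ and $(x,R^*)$ differ by a bounded function independent of $x$. Let $u_0$ approach the modulus of the given function in form norm, and let $\varepsilon\to0$. The strict energy bound is eventually satisfied, and the densities converge in $L^1$. The resulting couplings are tight, and (5.3) passes to a weak limit.

For such $u$, the function $\Delta u/u$ is continuous and equals $W(\cdot,R^*)-\lambda^*$ outside a compact subset of $\mathcal A$. Thus $u$ is the positive ground state of $-\Delta+\Delta u/u$, and Lemma 3.3 applies. Put $\psi=\nabla\log u$, and solve
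$$dX=2\psi(X)\,d\tau+\sqrt2\,dB,\qquad dX^*=2\varphi(X^*)\,d\tau+\sqrt2\,dB$$
with the same $B$ and independent initial data of laws $u^2dx$ and $\Phi^2dx$. Each process is stationary. Their difference $\zeta=X-X^*$ is differentiable in time, with
$$\dot\zeta=2\big(\psi(X)-\varphi(X^*)\big).$$

*Step 2: the midpoint process.* Put
$$Y=\tfrac12(X+X^*),\qquad b=\tfrac12\big(\psi(X)+\varphi(X^*)\big),\qquad R'=\tfrac12(R+R^*).$$
Then $dY=2b\,d\tau+\sqrt2\,dB$, and $Y$ stays in the convex set $\mathcal A$. Condition on the initial data. Lemma 3.4, the first inequality in (3.2) and the Feynman–Kac formula give
$$\mathbb E\int_0^t\big(|b|^2+W(Y,R')\big)\,d\tau\ge-\log\sup_y\big(e^{-tK_0(R')}1\big)(y).$$

By (4.3), the function $e^{-K_0(R')}1$ decays exponentially, so it lies in $L^2$. Also, $e^{-K_0(R')}$ maps $L^2$ boundedly into the bounded functions. Together with (5.1), this gives, for $t\ge2$,
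$$\mathbb E\int_0^t\big(|b|^2+W(Y,R')\big)\,d\tau\ge\lambda^*t-C(M,R).\tag{5.6}$$

We now bound the left-hand side from above. First,
$$|b|^2=\tfrac12|\psi(X)|^2+\tfrac12|\varphi(X^*)|^2-\tfrac1{16}|\dot\zeta|^2 .$$
Second, each $w_{il}$ has the convexity defect
$$\tfrac12w_{il}(s)+\tfrac12w_{il}(s')-w_{il}\Big(\frac{s+s'}2\Big)=Z\,\mathfrak m(s,s'),\qquad\mathfrak m(s,s')=\min\{|s|,|s'|\}\,1_{\{ss'<0\}} .$$
We keep two of these defects for each electron and set
$$\gamma_i=\tfrac1{16}\dot\zeta_i^2+\sum_{l\in\{k(i),\,k(i)+1\}}\mathfrak m(X_i-R_l,\;X_i^*-R_l^*).$$
By (4.2) and stationarity, the left-hand side of (5.6) is at most
$$\frac t2\big(\mathfrak k_R(u)+\lambda^*\big)-\sum_{i=1}^N\mathbb E\int_0^t\gamma_i\,d\tau .$$
Dividing by $t$, we obtain
$$\limsup_{t\to\infty}\frac1t\sum_{i=1}^N\mathbb E\int_0^t\gamma_i\,d\tau<\frac\delta2 .$$

Let $T,\mu,M_\eta$ be given by Lemma 5.3. By the last display, there is a deterministic $\tau_0\ge0$ such that
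$$\sum_{i=1}^N\mathbb E\,\Gamma_i\le T\delta,\qquad\text{where }\ \Gamma_i=\int_{\tau_0}^{\tau_0+T}\gamma_i\,d\tau .\tag{5.7}$$

*Step 3: a pathwise estimate.* Let $\Omega_i$ be the event that (5.4) holds for $X_i^*(\tau_0+\cdot)$. By stationarity, $\mathbb P(\Omega_i)\ge1-\eta$. For $l\in\{k(i),k(i)+1\}$, put
$$\theta_{il}=\zeta_i(\tau_0)-(R_l-R_l^*).$$
We claim that
$$\min\{\theta_{il}^2,1\}\le C_1\Gamma_i\quad\text{on }\Omega_i,\qquad C_1=\max\{256T,\,16/\mu\}.\tag{5.8}$$

Let $r=\min\{|\theta_{il}|,1\}$. We treat the case $\theta_{il}>0$; the other sign is symmetric. If $|\zeta_i-\zeta_i(\tau_0)|$ reaches $r/4$ during $[\tau_0,\tau_0+T]$, then Cauchy–Schwarz gives $\Gamma_i\ge r^2/(256T)$.

Otherwise, throughout this time interval,
$$X_i-R_l\ge X_i^*-R_l^*+3r/4 .$$
Whenever $X_i^*-R_l^*\in[-r/2,-r/4]$, the defect $\mathfrak m$ with index $l$ is then at least $r/4$. On $\Omega_i$, this happens for a total time of at least $\mu r/4$. Hence $\Gamma_i\ge\mu r^2/16$, and (5.8) is proved.

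*Step 4: conclusion.* Take $(x,x^*)=(X(\tau_0),X^*(\tau_0))$. By (5.8),
$$\mathbb E\min\{\theta_{i,k(i)}^2,1\}\le\eta+C_1\mathbb E\,\Gamma_i .$$
Summing over $i$ and using (5.7) gives (5.3).

For $i=Zk$, the difference $\theta_{ik}-\theta_{i,k+1}=R_{k+1}-R_k-a$ is not random. Since $\mathbb P(\Omega_i)\ge\frac12$, (5.8) gives
$$\min\{(R_{k+1}-R_k-a)^2,1\}\le8C_1\,\mathbb E\,\Gamma_{Zk}.$$
Summing over $k$ gives (5.2), with $C_\eta=8C_1T$. ∎

## 6. The thermodynamic limit

### 6.1. Comparison of the box with the alcove

Let $(\Psi,R)$ be a state in the box. Extend $u=\sqrt{N!}\,\Psi|_S$ by zero to $\mathcal A$. By Theorem 3.1 and Lemma 4.1, $u\in H^1_0(\mathcal A)$ is normalized and
$$\mathfrak k_R(u)=\mathcal E(\Psi,R).\tag{6.1}$$

**Lemma 6.1 (Cost of the walls).** *For $M\ge2$ we have $\lambda^*\le E_M\le\lambda^*+C$. Moreover, $E_M/M$ converges to $e_\infty=\inf_ME_M/M$.*

*Proof.* The lower bound follows from (5.1) and (6.1).

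For the upper bound, let $\chi_0$ vanish on $(-\infty,-h-1]$, equal one on $[-h,\infty)$, and be affine in between. Put $\chi(x)=\chi_0(x_1)\chi_0(L-x_N)$. By Lemma 5.2, we can fix $h>0$, independent of $M$, such that $\|\chi\Phi\|^2\ge\frac12$. The eigenvalue equation gives
$$\mathfrak k_{R^*}(\chi\Phi)=\lambda^*\|\chi\Phi\|^2+\int|\nabla\chi|^2\Phi^2\le(\lambda^*+4)\|\chi\Phi\|^2 .$$

Extended by zero, $\chi\Phi$ is an $H^1_0$ function on the simplex over $(-h-1,L+h+1)$. Since $V\le W$, it defines a state in this larger box with energy at most $\lambda^*+4$. Shrinking the box to length $L$ multiplies the energy by at most $(1+(2h+2)/L)^2$. As $\lambda^*\le CM$, this proves $E_M\le\lambda^*+C$.

Finally, two states can be concatenated: place their boxes side by side and multiply their wave functions on the simplices. The field vanishes at the junction, so the energies add. Thus $0\le E_{M+M'}\le E_M+E_{M'}$, and Fekete's lemma applies. ∎

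### 6.2. Proof of Theorem 2.3

By (6.1) and Lemma 6.1, a state with energy at most $E_M+\delta$ satisfies $\mathfrak k_R(u)<\lambda^*+C+\delta$. For $M\ge M_{1/2}$, the theorem follows from (5.2) with $\eta=\frac12$. For smaller $M$, the sum is at most $M_{1/2}$. ∎

### 6.3. Proof of Theorem 2.4

The limit $e_\infty$ exists by Lemma 6.1. Fix $\ell$ and $f$. For a state $(\Psi,R)$ and $\ell<k\le M-\ell$, put
$$f_k(\Psi,R)=\big\langle f\big((x_{Zk+j}-R_k)_{|j|\le\ell}\big)\big\rangle_\Psi,\qquad f^*_M=\int f\big((x_{Zk+j}-R^*_k)_{|j|\le\ell}\big)\,\Phi^2dx .$$
By $\sigma$-invariance, $f_M^*$ does not depend on $k$.

*Step 1: comparison with the finite crystal.* Let $\delta=\mathcal E(\Psi,R)-E_M$, and use the coupling of Proposition 5.1. For $i=Zk+j$ with $|j|\le\ell$,
$$(x_i-R_k)-(x_i^*-R_k^*)=\big[(x_i-R_{k(i)})-(x_i^*-R^*_{k(i)})\big]+\big[R_{k(i)}-R_k-(k(i)-k)a\big].$$
The second bracket is a sum of at most $\ell$ spacing errors near $k$. By (5.2), (5.3) and Cauchy–Schwarz, for $M\ge M_\eta$,
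$$\frac1M\sum_{\ell<k\le M-\ell}|f_k(\Psi,R)-f_M^*|\le C_f\Big(\eta+C_\eta\frac{1+\delta}M\Big)^{1/2}.\tag{6.2}$$
Since $\eta$ is arbitrary, the left-hand side tends to zero whenever $M\to\infty$ and $\delta/M\to0$.

*Step 2: convergence of the finite crystals.* Take a minimizer with $M$ nuclei and concatenate $M'$ copies of it. The resulting state has $MM'$ nuclei, and its excess energy per nucleus is at most $E_M/M-e_\infty$. For all but a fraction $2\ell/M$ of its indices, the values $f_k$ repeat those of the original minimizer.

Applying (6.2) to both states gives $f^*_{MM'}-f^*_M\to0$ as $M,M'\to\infty$. Exchanging the roles of $M$ and $M'$ shows that $(f_M^*)$ is a Cauchy sequence.

By Lemma 5.2, the laws of $(x_j-R_0^*)_{j\in\mathbb Z}$ under $\Phi^2dx$ are tight in $\mathbb R^{\mathbb Z}$. Since $\ell$ and $f$ were arbitrary, these laws converge weakly. Let $(\xi_j)$ have the limiting law. Part 1 follows from the $\sigma$-invariance of $\Phi$, and part 2 follows from (6.2).

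*Step 3: typical nuclei.* Choose a countable family of bounded Lipschitz test functions that determines finite-dimensional weak convergence. Fix $n$. By part 2, Theorem 2.3 and Markov's inequality, all but $o(M)$ indices $k$ have both of the following properties:

- the first $n$ test functions have expectations within $1/n$ of their limits;
- the $2n$ spacings nearest to $R^M_k$ are within $1/n$ of $a$.

Letting $n$ grow slowly enough with $M$ defines the sets $\mathcal K_M$ of part 3. ∎
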